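# Quantum Simulation with a Gate Count Proportional to the Space-Time Volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feynman asked for a simulation whose size is proportional to the space-time volume of the simulated system. For a lattice of $n$ qubits with finite-range interactions, evolved for a time $T$ with error $\varepsilon$, the gate counts of known digital simulations exceed $nT$ by a factor that grows with $\Lambda=\log(nT/\varepsilon)$. We remove this factor in the standard circuit model, where a gate may act on any pair of qubits. In every fixed dimension, $O(nT+n\Lambda+T\,\mathrm{poly}\,\Lambda)$ Clifford+T gates and $\mathrm{poly}\,\Lambda$ ancillas suffice. This is $O(nT)$ whenever $T\ge\Lambda$ and $n\ge\mathrm{poly}\,\Lambda$. If the couplings come from a fixed finite set, as in translationally invariant models, the term $n\Lambda$ improves to $n\log^*(nT/\varepsilon)$. The method simulates small regions with modest accuracy and lets many regions share a few circuits that coherently correct the error.

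## I. INTRODUCTION

> *"...by golly it's a wonderful problem, because it doesn't look so easy."* (Feynman, 1982)

Feynman (1982) proposed a standard for the efficiency of a simulator: the number of its elements should grow only in proportion to the space-time volume being simulated. Lloyd (1996) showed that local Hamiltonians can be simulated with polynomially many gates. That result is the basis of digital quantum simulation as reviewed by Georgescu, Ashhab, and Nori (2014), who also drew attention to the cost of accuracy (see Brown *et al.*, 2006; Clark *et al.*, 2009).

The gap to Feynman's standard has since narrowed (Table I). Product formulas on a lattice have almost linear cost (Childs and Su, 2019), and recently reached polylogarithmic overhead (Murota *et al.*, 2026). Haah *et al.* (2018), building on Osborne (2006), obtained polylogarithmic overhead by cutting the lattice into overlapping blocks. Shen *et al.* (2026) reduced it to one logarithm by correcting a product formula inside each block. These two block algorithms are the closest predecessors of the present work. A further reduction of the depth, using longer time steps, is announced in Senge (2026); we have seen only a summary and do not tabulate its bound. To our knowledge, no earlier construction has constant overhead, with or without restrictions on connectivity.

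**TABLE I.** Gate count divided by $nT$, with $\Lambda=\log_2(nT/\varepsilon)$. The earlier results use geometrically local gates with continuous parameters. Ours uses a finite gate set and unrestricted connectivity, and is shown for $n\ge\Lambda^K$, with $K$ the constant in the theorem below.

| Method | Overhead |
|---|---|
| Order-$k$ product formula (Childs and Su, 2019) | $O((nT/\varepsilon)^{1/k})$ |
| Haah *et al.* (2018) | $\mathrm{poly}\,\Lambda$ |
| Murota *et al.* (2026) | $O(\Lambda^2\log^2\Lambda)$ |
| Shen *et al.* (2026) | $O(\Lambda)$ |
| This work, arbitrary couplings | $O(1+\Lambda/T)$ |
| This work, fixed finite set of couplings | $O(1+\log^*(nT/\varepsilon)/T)$ |

The idea is as follows. We cut the lattice into boxes of size $\mathrm{poly}\,\Lambda$ and simulate each with error only $\delta=1/\mathrm{poly}\,\Lambda$. This error can be removed by an expensive circuit that is called on a branch of the wave function of weight $O(\delta)$. Few boxes call it at once, so a large group of boxes can share a few copies of it. The low-accuracy simulation of a box is an exponentially smaller instance of the original problem, and is treated in the same way. The overheads of the successive levels form a convergent product.

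Several ingredients are known. Coherent correction of an approximate simulation appears in Novo and Berry (2017), Zeng *et al.* (2022), and Shen *et al.* (2026). Control qubits that are rarely excited were exploited by Cleve *et al.* (2009) and Berry *et al.* (2014). Savings from producing many copies of one unitary were studied by Kretschmer (2022) and Gosset *et al.* (2024). A convergent product of overheads also occurs in the concatenated codes of Yamasaki and Koashi (2024). The new elements here are the sharing of corrections between different regions, and a representation of errors that lets each level correct everything left by the previous one, including failures of the sharing itself.

Section II states the result, and Section III defines the representation of errors. Section IV constructs the building blocks, and Section V assembles them and counts the gates. Readers interested only in consequences and limitations can go from Section II to Sections VI and VII.

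## II. THE PROBLEM

Let $\Omega\subset\mathbb Z^D$ be a rectangular box with $n$ sites and one qubit per site, and let

$$H=\sum_P c_P P,\qquad -1\le c_P\le1. \tag{1}$$

The sum runs over the nonidentity Pauli strings in $\Omega$ whose support has diameter at most $R$ in the maximum norm. Both $D$ and $R$ are fixed. We fix a power of two $g$, depending only on them, such that there are at most $gn$ strings and each overlaps at most $g$ strings. For a region $Y$, let $H_Y$ be the sum of the terms supported in $Y$, and put $U_Y(t)=e^{-iH_Yt}$.

Circuits are unitary and consist of Clifford+T gates acting on arbitrary qubits. A circuit may use a workspace, and $\Pi$ denotes the projector onto the all-zero state of that workspace. The number of gates in a circuit $\mathcal A$ is $|\mathcal A|$.

**Theorem** — *There is a constant $K$ with the following property. Let $T\ge1$, $0<\varepsilon\le1/4$ and $\Lambda=\log_2(nT/\varepsilon)$. For every Hamiltonian (1) there is a circuit $\mathcal A$ with $O(\Lambda^K)$ workspace qubits such that*

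$$\|(\mathcal A-e^{-iHT})\Pi\|\le\varepsilon,\qquad |\mathcal A|=O\!\left(nT+n\Lambda+T\Lambda^K\right). \tag{2}$$

*If all couplings belong to a fixed finite set, the gate count can be reduced to*

$$|\mathcal A|=O\!\left(nT+n\log^*(nT/\varepsilon)+T\Lambda^K\right). \tag{3}$$

Here $\log^*$ is the iterated logarithm. The error is in operator norm, so it covers all input states and includes the final state of the workspace. Constants, and the polynomials denoted by poly and polylog, depend only on $D$, $R$ and, for Eq. (3), the finite set.

## III. DEFINITIONS

To correct an error $E$ of size $\delta$, we need a circuit for $E/\delta$ that is much cheaper than $1/\delta$. A norm bound on $E$ does not supply one. We therefore use a stronger notion of smallness.

### A. Parameters and encodings

A *parameter* is a number $v\in[0,1]$ with a specified binary expansion. We write $c_P=2v_P-1$. Our circuits depend on parameters only through *read gates*, each of which is a NOT or an identity according to one digit of one parameter. Congruent boxes can therefore use the same circuit, each reading its own couplings.

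We call the couplings *$b$-digit* if each digit of $v_P$ is a prescribed function of the first $b$ digits, the same for all $P$ and computable with $O(1)$ gates. There are two cases of interest. In the first, all digits after the $b$th are zero. In the second, the couplings lie in a fixed finite set, possibly rescaled by a common factor in $[1/2,1]$. Then $b=O(1)$ digits identify each value.

A circuit $\mathcal C$ *encodes* an operator $X$ if $\langle0|\mathcal C|0\rangle=X$, where $|0\rangle$ is the state of some ancillas. The encoding has *cost* $(M,w)$, with $M\ge w\ge1$, if it has at most $M$ gates and $w$ ancillas and reads only the first $w$ digits of each parameter.

Reversible classical logic and controlled Clifford+T gates have exact Clifford+T implementations (Giles and Selinger, 2013). Given $N$ encodings of cost $(M,w)$, the following standard constructions are thus exact (Childs and Wiebe, 2012; Low and Wiebe, 2018; Gilyén *et al.*, 2019).

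**Products** — The product is encoded at cost $O(N(M+\log N),\,w+\log N)$. The ancillas are reused, and a counter is incremented after each factor if they are nonzero.

**Selections** — The operator $\sum_i|i\rangle\langle i|\otimes X_i$ is encoded at the same cost, by controlling the $i$th circuit on $|i\rangle$.

**Combinations** — If the $\lambda_i$ are nonzero integer multiples of $2^{-h}$ and the *weight* $\sum_i|\lambda_i|$ is at most one, then $\sum_i\lambda_iX_i$ is encoded at cost $O(N(M+h),\,w+h)$. A uniform superposition of $2^h$ values is prepared, and $2^h|\lambda_i|$ of them select $\pm X_i$. The remaining values flip an ancilla and so contribute zero.

### B. Refinable and small operators

Fix an integer $a\ge2$, whose value is chosen in Lemma 3. An operator $X$ is *refinable at cost* $(M,w)$ if it is the limit of *approximants* $X_k$ such that, for all $k\ge j\ge0$, both

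$$X_k\qquad\text{and}\qquad 2^j(X_k-X_j) \tag{4}$$

have encodings of cost $(k+1)^a(M,w)$. An operator $E$ is *$\lambda$-small* at a given cost if $E/\lambda$ is refinable at that cost. In particular, $\|E\|\le\lambda$.

It is enough to encode $2^{j-h}(X_k-X_j)$ in Eq. (4) for some fixed $h$. Replacing $X_k$ by $X_{k+h}$ then gives valid approximants, at a cost larger by a factor $(h+1)^a$. We call this a *shift* by $h$.

**Lemma 1** — *For each fixed $a\ge2$, the following rules hold.*

1. *Encoded operators, and adjoints of refinable operators, are refinable at the same cost. Parameters, couplings and fixed numbers in $[-1,1]$ are refinable at cost $O(1)$.*
2. *Let $N$ operators be refinable at cost $(M,w)$. Their product, their selection and, if $N$ is a power of two, their mean are refinable at cost $(\mathrm{poly}(N)M,\ \mathrm{polylog}(N)w)$.*
3. *If $X$ is refinable at cost $(M,w)$, then $X-X_j$ is $2^{-j}$-small at cost $(j+1)^a(M,w)$.*
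4. *If $X(v_1,\dots,v_r)$ is refinable at cost $(M,w)$, its average over $1\ge v_1\ge\dots\ge v_r\ge0$ is refinable at cost $\mathrm{poly}(r)(M,w)$.*

*Proof.* For rule 1, use constant approximants, inverse circuits, and the partial sums of $v=\sum_i z_i2^{-i}$ and $2v-1=\sum_i(2z_i-1)2^{-i}$. The numbers $z_i$ and $2z_i-1$ are encoded with $O(1)$ gates, so the required combinations cost $O((k+1)^2)$.

For rule 2, apply the operation to the $k$th approximants. Selections and means are linear. The difference of two products telescopes into $N$ terms, each equal to $2^{-j}$ times a product of encoded operators. A shift by $\lceil\log_2N\rceil$ completes the argument.

For rule 3, take $Y_k=2^j(X_{j+k}-X_j)$. Then $2^l(Y_k-Y_l)=2^{j+l}(X_{j+k}-X_{j+l})$, and $j+k+1\le(j+1)(k+1)$.

For rule 4, consider an encoding that reads $h=(k+1)^aw$ digits of each parameter. Prepare $r$ registers of $h$ qubits in uniform superposition and sort them reversibly, using $O(r^2h)$ gates and ancillas. Replace the corresponding read gates by CNOTs from the sorted registers. Afterwards, undo the sorting and the preparation. Sorting commutes with truncation to $h$ digits, so this encodes the exact average. The averages converge because $\|X-X_k\|\le2^{-k}$ uniformly. ∎

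We use three consequences without further comment. A $\lambda$-small operator is $\lambda'$-small for $\lambda'\ge\lambda$. It remains $\lambda$-small when multiplied by refinable operators. A sum of $N$ such operators is $2N\lambda$-small.

## IV. DIGITAL QUANTUM SIMULATION WITH SHARED CORRECTIONS

### A. Unitary evolution

We first write oblivious amplitude amplification (Berry *et al.*, 2014, 2015) with an exact remainder.

**Lemma 2** — *Let $\mathcal S$ be unitary, let $\Pi_{\rm in}$ and $\Pi_{\rm out}$ be projectors, and put*

$$X=\Pi_{\rm out}\mathcal S\Pi_{\rm in},\qquad W=-\mathcal S(2\Pi_{\rm in}-1)\mathcal S^\dagger(2\Pi_{\rm out}-1)\mathcal S. \tag{5}$$

*Then $\Pi_{\rm out}W\Pi_{\rm in}=3X-4XX^\dagger X$. If $2X=J-\Delta$ and $J^\dagger J=\Pi_{\rm in}$, then*

$$W\Pi_{\rm in}-J=-\Delta+\mathcal S\,(J^\dagger\Delta+2\Delta^\dagger X). \tag{6}$$

*Proof.* Multiplying out Eq. (5) gives $W\Pi_{\rm in}=2X+\mathcal S(\Pi_{\rm in}-4X^\dagger X)$. Projecting gives the first claim, and substituting $2X=J-\Delta$ gives the second. ∎

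The next lemma puts the Taylor-series method of Berry *et al.* (2015) into the form of Eq. (4).

**Lemma 3** — *The constant $a$ can be chosen so that the following holds. Let $H'$ be the sum of any subset of the terms of $H$, let $t\neq0$ be an integer, and let $v$ be a parameter. Then $e^{-itvH'}$ is refinable at cost $(\mathrm{poly}(n|t|),\ \mathrm{polylog}(n|t|))$.*

*Proof.* Let $N$ be the least power of two with $N\ge gn|t|$. The operator $G=tvH'/N$ is a mean of $N$ operators of the form $\pm vc_PP$ or $0$. It is therefore refinable already with exponent $2$ in place of $a$. We have

$$\tfrac12e^{-iG/2}=\sum_{\nu\ge0}2^{-\nu-1}Z_\nu,\qquad Z_\nu=\frac{1}{\nu!}(-iG)^\nu .$$

Regard $Z_\nu$ as a product of $\nu+1$ refinable factors, and let $Z_{\nu,k}$ be the product of their $k$th approximants. The operator $Y_k=\sum_{\nu<k}2^{-\nu-1}Z_{\nu,k}$ is encoded. Telescoping the terms with $\nu<j$ expresses $Y_k-Y_j$ as a combination of $O((k+1)^2)$ encoded operators, of weight at most

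$$2^{-j}\sum_{\nu\ge0}(\nu+1)2^{-\nu-1}+\sum_{\nu\ge j}2^{-\nu-1}=3\cdot2^{-j}.$$

By Lemma 2, $X_k=3Y_k-4Y_kY_k^\dagger Y_k$ is encoded, and it converges to $e^{-iG/2}$. Another telescoping shows that $X_k-X_j$ is a combination of weight at most $45\cdot2^{-j}$, so a shift by $6$ gives valid approximants.

These encodings have the stated cost times a polynomial in $k$ whose degree is an absolute constant. We choose $a\ge2$ to be at least that degree. Finally, apply rule 2 to $e^{-itvH'}=(e^{-iG/2})^{2N}$. ∎

### B. Cutting the lattice

The decomposition in this subsection is due to Haah *et al.* (2018). To show that its error is small in our sense, we follow the usual proof of the Lieb-Robinson bound (Lieb and Robinson, 1972; Hastings and Koma, 2006) without taking norms.

**Lemma 4** — *Let $\Omega$ be partitioned into $A,B,C$ with $\mathrm{dist}(A,C)>(r+1)R$, where $r$ and $t\ne0$ are integers and $r\ge11g|t|$. Then*

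$$E=U_\Omega(t)-U_{AB}(t)\,U_B(-t)\,U_{BC}(t) \tag{7}$$

*is $n^22^{-r}$-small at cost $(\mathrm{poly}(nr),\ \mathrm{poly}(r\log 2n))$.*

*Proof.* We take $t>0$; otherwise change the sign of $H$. Write $O(u)=U_B(u)^\dagger OU_B(u)$. The terms touching $C$ sum to $\partial=H_\Omega-H_{AB}=H_{BC}-H_B$.

Put $\Gamma(u)=U_{BC}^\dagger U_BU_{AB}^\dagger U_\Omega$, with all factors at time $u$. Then $E=U_{AB}(t)U_B(-t)U_{BC}(t)[\Gamma(t)-1]$, and

$$\Gamma'(u)=iU_{BC}^\dagger U_B\left[\partial(u)-U_{AB}^\dagger\,\partial\,U_{AB}\right]U_{AB}^\dagger U_\Omega .$$

The expression in brackets equals

$$i\int_0^u du'\;U_{AB}(u-u')^\dagger\,[\partial(u'),\,H_{AB}-H_B]\,U_{AB}(u-u').$$

Thus $E$ is a double integral of a sum of commutators $[P_0(u'),Q]$, multiplied by couplings and evolutions. Here the string $P_0$ touches $C$ and the string $Q$ touches $A$.

For a string $P$, let $H^P$ be the sum of the terms of $H_B$ that overlap it, and put $Z_P(u)=e^{iH_Bu}e^{-i(H_B-H^P)u}$. Then $P(u)=Z_P(u)PZ_P(u)^\dagger$ and $Z_P'(u)=iH^P(u)Z_P(u)$. Hence $Z_P^\dagger[P(u),Q]Z_P=[P,Z_P^\dagger QZ_P]$. If $P$ and $Q$ have disjoint supports, this vanishes at $u=0$, and integrating its derivative gives

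$$[P(u),Q]=-i\sum_{P'}c_{P'}\int_0^u du'\;Z_P(u)\Big[P,\;Z_P(u')^\dagger\,[P'(u'),Q]\,Z_P(u')\Big]Z_P(u)^\dagger, \tag{8}$$

where $P'$ runs over the at most $g$ terms of $H^P$.

Iterating Eq. (8) produces chains $P_0,P_1,\dots$ of overlapping strings. The support of $P_l$ lies within distance $(l+1)R$ of $C$, and that of $Q$ lies within distance $R$ of $A$. The strings $P_0,\dots,P_{r-1}$ are therefore disjoint from $Q$, and Eq. (8) can be applied $r$ times. After expanding the $r+1$ commutators, we obtain $E$ as an integral over $t\ge u_1\ge\dots\ge u_{r+2}\ge0$ of a sum of products.

Let $\hat n<2n$ be the least power of two with $\hat n\ge n$. Padded with zeros, the sum has $(g\hat n)^2g^r2^{r+1}$ terms. Hence $E=\lambda\bar X$, where $\bar X$ is the average over terms and times, and

$$\lambda=(g\hat n)^2g^r2^{r+1}\frac{t^{r+2}}{(r+2)!}\le2n^2\left(\frac{2egt}{r+2}\right)^{r+2}\le n^22^{-r}.$$

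It remains to show that $\bar X$ is refinable. A circuit with $\mathrm{poly}(nr)$ gates on a register of $O(r\log2n)$ qubits prepares the uniform superposition of the choices and writes down the labels of $Q,P_0,\dots,P_r$. Each product has $O(r)$ factors, and each factor is determined by at most two labels and the bit that orders one commutator. It is thus a selection among $\mathrm{poly}(n)$ operators, with zero selected for illegal choices.

Up to powers of $i$, these operators are strings, couplings, and evolutions for times $\pm u_l=\pm tv_l$. They are refinable by Lemma 3 and rule 1. Apply rule 2 to the product, including the preparation and its inverse, and count the register among the ancillas. This averages over the terms. Rule 4 then averages over the times. ∎

**Lemma 5** — *With $r$ and $t$ as above, let $\ell>d=(r+1)R$ be an integer. There is a product of at most $3^D$ layers, each consisting of evolutions for a common time $\pm t$ on disjoint boxes, with the following properties.*

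- *The boxes have at most $3^D$ shapes and sides at most $2\ell$.*
- *Their number is at most $\max(1,2n/\ell)$, and their total volume is at most $(1+2d/\ell)^Dn$.*
- *The difference between the product and $U_\Omega(t)$ is $2n^32^{-r}$-small at cost $(\mathrm{poly}(nr),\ \mathrm{poly}(r\log2n))$.*

*Proof.* An axis of length $N<2\ell$ is not cut. Otherwise divide it into consecutive intervals $J_1,\dots,J_\kappa$, all of length $\ell$ except the last, whose length lies in $[\ell,2\ell)$. Let $B_l$ consist of the first $d$ points of $J_{l+1}$, and put $I_l=J_l\cup B_l$ and $I_\kappa=J_\kappa$. We use the same symbols for the corresponding slabs.

Apply Lemma 4 successively to $J_l\cup\dots\cup J_\kappa$ with overlap $B_l$. Place $U_{I_l}$ on the left for odd $l$, and on the right for even $l$ by exchanging the roles of $A$ and $C$. Commuting factors on disjoint slabs gives

$$\prod_{l\ \rm odd}U_{I_l}(t)\;\prod_lU_{B_l}(-t)\;\prod_{l\ \rm even}U_{I_l}(t).$$

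There are at most $2N/\ell\le N$ intervals, of at most three lengths and total length at most $(1+2d/\ell)N$. Repeating the construction along each axis gives the geometric claims. Lemma 4 is used at most $n$ times, and each use changes the product by an operator (7) multiplied by at most $n$ evolutions. Lemmas 1 and 3 give the last claim. ∎

### C. Sharing the correction

The following lemma is the central step. It makes the error exponentially small while running the approximate circuit only once per box, with an expensive part whose size does not depend on the number of boxes.

**Lemma 6** — *Let $m$ be a power of two and $\delta=1/(128m^2)$. Consider $m'\le m$ disjoint congruent boxes of volume $V$, with $b$-digit couplings, each to be evolved by its own $U=U_Y(t)$ for an integer $t\ne0$. Suppose that a circuit $\mathcal A$ for this shape makes $(\mathcal A-U)\Pi$ $\delta$-small at cost $(M,w)$, and that $\mathcal A$ itself has cost $(M,w)$, with its workspace counted as ancillas. Assume $M\ge V,|t|$, and let $q\ge\max(2,w,\log_2m)$ be an integer.*

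*Then there is a circuit $\mathcal B$ for the whole group with*

$$|\mathcal B|\le m'\Big[\,|\mathcal A|+O\big(V\min(b,q^{a+1})\big)+q^c\Big]+Mq^c \tag{9}$$

*such that $(\mathcal B-\bigotimes U)\Pi$ is $O(2^{-q})$-small. Here $c\ge1$ is an integer constant. The cost of this error and the cost of $\mathcal B$ are $\mathrm{poly}(mMq)$.*

The proof has three steps.

**Correcting one box** — The operator

$$F=\delta^{-1}(\mathcal A^\dagger U-1)\Pi=-\delta^{-1}\mathcal A^\dagger(\mathcal A-U)\Pi$$

is refinable at cost $O(M,w)$. Its approximant $F_q$ is encoded by a circuit $\mathcal F$ of cost $O(q^aM,\,q^{a+1})$.

Give each box its own workspace for $\mathcal A$, its own ancillas for $\mathcal F$ (at least one), and an index register of $h=2\log_2m+8$ qubits. Thus $2^{-h}=\delta/2$. A box is *flagged* when its index is $11\ldots1$, and $\Phi$ denotes the projector onto this value. Define a unitary $\mathcal S$, controlled by the index, as follows.

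- If the first index bit is zero, it does nothing.
- If the box is flagged, it applies $\mathcal F$.
- Otherwise it flips one ancilla of $\mathcal F$.

Let $\Pi_{\rm out}$ project the index onto the uniform superposition $|+\rangle$ and the ancillas of $\mathcal F$ onto zero. Let $\Pi_{\rm in}=\Pi_{\rm out}\Pi$, where $\Pi$ refers to the workspace of $\mathcal A$. In the notation of Lemma 2,

$$2X=(1+\delta F_q)\Pi_{\rm in}=J-\Delta,\qquad J=\mathcal A^\dagger U\,\Pi_{\rm in},\qquad \Delta=\delta(F-F_q)\Pi_{\rm in}.$$

We have $J^\dagger J=\Pi_{\rm in}$, and $\Delta$ is $\delta2^{-q}$-small by rule 3. All other factors in Eq. (6) are refinable, so $(\mathcal AW-U)\Pi_{\rm in}$ is $O(\delta2^{-q})$-small.

Now prepare $|+\rangle$ in every box, apply $W$ to all boxes in step, apply $\mathcal A$ to each, and undo the preparation. Telescoping over the boxes shows that the total error is $O(m\delta2^{-q})$-small, and hence $O(2^{-q})$-small. The reflections do not touch the system qubits. Apart from $\mathcal A$ and the three controlled applications of $\mathcal F^{\pm1}$, the procedure therefore uses $\mathrm{poly}(q)$ gates per box.

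**Routing** — Let $\mathcal N$ be the operation that applies $\mathcal F$, or $\mathcal F^\dagger$, to every flagged box. We replace each of its three occurrences by an operation $\widetilde{\mathcal N}$ that agrees with $\mathcal N$ when at most $q$ boxes are flagged, and is the identity otherwise.

To implement $\widetilde{\mathcal N}$, first use read gates to load the leading $\min(b,O(q^{a+1}))$ digits of each box's couplings into a register. These determine all the digits read by $\mathcal F$. The *payload* of a box consists of this register, the system qubits, the workspace of $\mathcal A$ and the ancillas of $\mathcal F$. It has $O(V\min(b,q^{a+1})+q^{a+1})$ qubits.

We provide $q$ *processors*. A processor is a payload-sized register on which a controlled $\mathcal F^{\pm1}$ is run, with each read gate replaced by $O(1)$ gates that consult the loaded digits. It can therefore serve any box.

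Payloads are moved through a superconcentrator. This is a directed acyclic graph with $q$ sources and $q$ sinks in which, for every $f$, any $f$ sources can be joined to any $f$ sinks by vertex-disjoint paths. Explicit superconcentrators with $O(q)$ edges exist (Gabber and Galil, 1981).

Divide the boxes into bunches of $q$, and reversibly count the flags. If there are at most $q$ in total, treat the bunches in turn. The payloads of the current bunch are the sources, the processors are the sinks, and the other vertices are scratch registers. A reversible maximum-flow computation, with $\mathrm{poly}(q)$ gates, finds disjoint paths from the flagged boxes to the first unused processors. Controlled swaps along the edges, in topological order, then move the payloads along these paths.

After the last bunch, run the occupied processors. Then undo the swaps, the path computations, the counting and the loading. The indices and loaded digits have not changed, so all scratch registers return exactly to zero. If there are more than $q$ flags, no swap or processor is activated.

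Each bunch uses $O(q)$ controlled payload swaps, which is $O(1)$ per box. The processors and a possible incomplete bunch use $M\,\mathrm{poly}(q)$ gates. This proves Eq. (9).

**Overflow** — We must show that replacing $\mathcal N$ by $\widetilde{\mathcal N}$ causes an error that is small in the sense of Section III. On clean scratch registers,

$$\widetilde{\mathcal N}-\mathcal N=(1-\mathcal N)\,\Phi_{>q},$$

where $\Phi_{>q}$ projects onto more than $q$ flags. Telescope over the three replacements, keeping unmodified operations on the right. Each term is a difference of two encoded operators, multiplied by $\Phi_{>q}\bigotimes_iO^{(i)}$. Here $O^{(i)}$ is the copy on box $i$ of one of

$$O_1=\Pi_{\rm in},\qquad O_2=(2\Pi_{\rm out}-1)\mathcal SO_1,\qquad O_3=(2\Pi_{\rm in}-1)\mathcal S^\dagger O_2 .$$

Since $\Phi|+\rangle\langle+|=2^{-h/2}|1\ldots1\rangle\langle+|$, both $\Phi\Pi_{\rm in}$ and $\Phi\Pi_{\rm out}$ equal $2^{-h/2}$ times an encoded operator. Also, $\Phi$ commutes with $\mathcal S$. It follows that $\Phi O_1$, $\Phi O_2$ and $\Phi O_3$ are combinations of weights $2^{-h/2}$, $3\cdot2^{-h/2}$ and $5\cdot2^{-h/2}$. As $2^{-h/2}=1/(16m)$, the operator $2m\,\Phi O^{(i)}$ is encoded in all three cases.

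Classifying configurations by their first $q+1$ flagged boxes gives

$$\Phi_{>q}\bigotimes_iO^{(i)}=(2m)^{-(q+1)}\sum_{i_0<\dots<i_q}\ \bigotimes_iY_i, \tag{10}$$

where

$$Y_i=\begin{cases}2m\,\Phi O^{(i)}, & i\in\{i_0,\dots,i_q\},\\ (1-\Phi)O^{(i)}, & \text{other } i<i_q,\\ O^{(i)}, & i>i_q.\end{cases}$$

Each $Y_i$ is a selection among three encoded operators. Prepare a uniform superposition of all $m^{q+1}$ tuples, and assign zero to those that are not increasing or name an absent box. Apply the $Y_i$ and undo the preparation. This encodes $2^{q+1}$ times the operator (10) at cost $\mathrm{poly}(mMq)$. The overflow error is therefore $O(2^{-q})$-small.

Every application of Lemmas 1 and 3 in this proof involves $\mathrm{poly}(mMq)$ resources, which gives the remaining cost claims. ∎

## V. RESOURCE ESTIMATION

### A. The recursion

**Proposition** — *There are constants $p$ and $K$ with the following property. Let $s\ge2$ and $t$ be integers, with $n\le2^s$ and $1\le|t|\le2^s$, and let the couplings be $b$-digit. Then there is a circuit $\mathcal A$ such that:*

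*(I) The error $(\mathcal A-U_\Omega(t))\Pi$ is $2^{-s}$-small. Its cost, and that of $\mathcal A$, are at most $((n|t|)^ps^K,\ s^K)$.*

*(II) The gate count satisfies $|\mathcal A|\le\alpha_sn|t|+\beta_sn+s^K|t|$, where $\alpha_s=O(1)$, and $\beta_s$ is both $O(b+\log^{a+1}s)$ and $O(b\log^*s)$.*

We use induction on $s$. The constants will be chosen in the order $p$, $K$, $s_0$, where $s_0$ is the threshold at which the recursion starts. The polynomials in Lemmas 1–6 depend on none of them.

**Small instances** — Let $U_j$ be an approximant of $U=U_\Omega(t)$ from Lemma 3. Apply Lemma 2 to an encoding of $U_j/2$, with $\Pi_{\rm in}=\Pi_{\rm out}=\Pi$, $J=U\Pi$ and $\Delta=(U-U_j)\Pi$. For $j=s+O(1)$, the circuit $W$ has a $2^{-s}$-small error. Both the circuit and the error have cost

$$(\mathrm{poly}(n|t|)\,\mathrm{poly}(s),\ \mathrm{poly}(s)). \tag{11}$$

This gives (I) for all $s$, provided that $p$ and $K$ are large enough. We use this circuit for $s<s_0$, where (II) holds with $\alpha_s=4^{ps_0}s_0^K$ and $\beta_s=0$.

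**Construction** — For $s\ge s_0$, set

$$q=4s,\qquad L=q^{a+2},\qquad r=11gL,\qquad d=(r+1)R,\qquad \ell=dq^c,$$

$$M=\big((2\ell)^DL\big)^ps,\qquad m=2^{\lceil\log_2(Mq^c)\rceil},\qquad s'=2\log_2m+7 .$$

The number $m$ is bounded by a power of $s$ that depends on $p$ but not on $K$. Thus $s'=O(\log s)$. Once $p$ and $K$ are fixed, we can choose $s_0$ so that

$$s'\le s/2\qquad\text{and}\qquad (s')^K\le s\qquad\text{for all } s\ge s_0. \tag{12}$$

Divide the evolution into $\lceil|t|/L\rceil$ rounds, each of integer duration at most $L$, and apply Lemma 5 to each round. Every box has volume at most $(2\ell)^D\le2^{s'}$, and $L\le2^{s'}$. The induction hypothesis supplies a circuit for it whose error is $2^{-s'}$-small, where $2^{-s'}=1/(128m^2)$. By Eq. (12), the costs are at most $(M,s)$. The hypotheses of Lemma 6 are therefore satisfied.

Within each layer, collect boxes of equal shape into groups of $m$. At most $9^D$ groups per round are incomplete. Apply Lemma 6 to the groups one after another, using the same workspace for all of them. This defines $\mathcal A$.

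**Errors** — If $\mathcal B_l$ are the group circuits and $U^{(l)}$ their targets, then

$$\big(\mathcal B_N\cdots\mathcal B_1-U^{(N)}\cdots U^{(1)}\big)\Pi=\sum_l\mathcal B_N\cdots\mathcal B_{l+1}\,\big(\mathcal B_l-U^{(l)}\big)\Pi\;U^{(l-1)}\cdots U^{(1)} .$$

Reusing the workspace therefore causes no additional error. There are at most $n|t|\le2^{2s}$ groups, each with an $O(2^{-4s})$-small error. There are also at most $|t|$ errors from Lemma 5, each $O(2^{-4s})$-small because $r\ge7s$. The total error is $O(2^{-2s})$-small, and hence $2^{-s}$-small if $s_0$ is large enough.

This error is a sum of $O(n|t|)$ products, each with $O(n|t|)$ factors. Since $M,q,r\le m$, Lemmas 1, 3, 5 and 6 bound its cost, and that of $\mathcal A$, by

$$(\mathrm{poly}(n|t|)\,\mathrm{poly}(m),\ \mathrm{poly}(m)). \tag{13}$$

We now choose the constants. First take an integer $p\ge1$ at least as large as the exponents of $n|t|$ in Eqs. (11) and (13). This fixes $m$ as a function of $s$. Next take $K$ so large that $s^K$ dominates the remaining factors in those equations, as well as $(9^D+3)m$. Finally choose $s_0$. This proves (I).

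**Gate count** — Put $\mu_s=\min(b,(4s)^{a+1})$. By Eqs. (9) and (12), a box of volume $V$ in a round of duration $\tau$ uses at most

$$\alpha_{s'}V\tau+\beta_{s'}V+s\tau+O(V\mu_s)+q^c$$

gates. Each group uses a further $Mq^c\le m$ gates. This is at most one per box for complete groups, and at most $9^Dm$ per round for the incomplete ones.

In each round the total volume is at most $(1+\eta)n$, with $\eta=(1+2q^{-c})^D-1=O(1/s)$. Summing over boxes and rounds gives

$$|\mathcal A|\le(1+\eta)n\Big[\alpha_{s'}|t|+\big(\beta_{s'}+O(\mu_s)\big)\Big(1+\frac{|t|}{L}\Big)\Big]+\Big(1+\frac{2n}{\ell}\Big)(s+q^c+1)|t|+9^Dm|t| .$$

The terms without a factor $n$ sum to at most $s^K|t|$, and $(s+q^c+1)/\ell=O(1/s)$. The inequality in (II) thus holds with

$$\beta_s=(1+\eta)\big(\beta_{s'}+O(\mu_s)\big),\qquad \alpha_s=(1+\eta)\alpha_{s'}+\frac{\beta_s}{L}+O(1/s). \tag{14}$$

Each member of the sequence $s,s',s'',\dots$ is at most half of the preceding one. The sum of their reciprocals is therefore bounded, and so is the product of the factors $1+\eta$. Consequently,

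$$\beta_s=O(\mu_s+\mu_{s'}+\mu_{s''}+\cdots). \tag{15}$$

In particular $\beta_s=O(s^{a+1})$, so $\beta_s/L=O(1/s)$, and Eq. (14) gives $\alpha_s=O(1)$.

Since $s'=O(\log s)$, the sum (15) has $O(\log^*s)$ terms, each at most $b$. The terms after the first add up to $O(\log^{a+1}s)$. This proves both bounds on $\beta_s$. ∎

### B. Proof of the theorem

Put $t=\lceil T\rceil$, rescale $H$ by $T/t$, and take $s=\lceil\Lambda\rceil+1$. Then $n,t\le2^s$ and $2^{-s}\le\varepsilon/2$.

For arbitrary couplings, set all digits after the first $b=\lceil\log_2(4gnt/\varepsilon)\rceil$ to zero. This changes the evolution by at most $gnt\,2^{1-b}\le\varepsilon/2$. The proposition gives $\beta_s=O(\Lambda)$, and Eq. (2) follows.

For couplings in a fixed finite set, no truncation is needed and $b=O(1)$. Then $\beta_s=O(\log^*s)$, which gives Eq. (3). ∎

### C. Comparison with lower bounds

At $T=1$, a simulation of $H=\sum_x\sigma^z_x$ must act on every qubit. For $n\ge\Lambda^K$, Eq. (3) is therefore optimal at fixed time up to the iterated logarithm.

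For long times, Haah *et al.* (2018) proved that some piecewise-constant one-dimensional Hamiltonians require $nT$ gates, up to logarithmic factors, whenever $T\le4^n$. Their bound allows unrestricted connectivity and arbitrary two-qubit gates. We do not prove a matching long-time lower bound for time-independent Hamiltonians.

The term $n\Lambda$ cannot simply be dropped from Eq. (2). Take $T=1$ and $H=\sum_xc_x\sigma^z_x$, with each $c_x\in[0,1]$ a multiple of $4\varepsilon$. This gives at least $(4\varepsilon)^{-n}$ evolutions, with pairwise distances at least $\sin4\varepsilon>2\varepsilon$. There are $G^{O(G)}$ Clifford+T circuits with at most $G\ge n$ gates, so $G\log G$ must be at least of order $n\log(1/\varepsilon)$. For $\varepsilon=2^{-n^{1/K}}$, this makes $G$ superlinear in $n$, whereas $nT+T\Lambda^K=O(n)$.

## VI. APPLICATIONS

**Spin models** — For Ising and Heisenberg models in any fixed dimension, with arbitrary bounded disorder, $O(nT)$ gates give inverse-polynomial error whenever $\log n\le T\le\mathrm{poly}(n)$. For example, the random-field Heisenberg chain at $T=n$, used as a benchmark by Childs *et al.* (2018), requires only $O(n^2)$ gates. For a fixed model without disorder, or with binary disorder, the linear bound holds already for $T\ge\log^*n$.

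**Energy estimation** — Controlling a circuit changes its size by a constant factor. Given an eigenstate, phase estimation finds its total energy to within $\xi\le1$, with constant success probability, using $O(\log(n/\xi))$ controlled evolutions of total duration $O(1/\xi)$. Durations below one are handled by rescaling $H$. Equation (2) then gives

$$O\big(n/\xi+(n+1/\xi)\,\mathrm{polylog}(n/\xi)\big)$$

gates, so the leading term has no logarithmic factor.

**Driven systems** — Suppose that $H$ is constant on each unit time interval, with couplings from a fixed finite set, and that $n\ge\Lambda^K$. Applying Eq. (3) to each interval with error $\varepsilon/\lceil T\rceil$ gives $O(nT\log^*(nT/\varepsilon))$ gates.

## VII. CONCLUDING REMARKS

Measured by the number of gates, lattice dynamics can be simulated at a cost proportional to its space-time volume, provided that neither the system nor the evolution time is very small. Accuracy then enters only through additive terms, even when the gates come from a finite set.

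The result is asymptotic. The threshold $s_0$, and with it the constant in front of $nT$, is very large in this proof, and we claim no advantage at practical sizes. The construction also uses gates between distant qubits and does not improve the circuit depth. In a nearest-neighbor architecture, moving payloads to the processors would no longer have negligible cost. Moreover, Shen *et al.* (2026) showed that nearest-neighbor circuits for the XXZ model need depth of order at least $\log n/\log\log n$ at fixed time and small fixed error. Whether $O(nT)$ nearest-neighbor gates suffice at long times, and whether the iterated logarithm can be removed at short times, are not settled by this work.
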